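\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\iu}{\mathrm{i}}
\newcommand{\ov}{\overline}
\newcommand{\Si}{\Sigma}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\Ree}{Re}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Span}{span}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\begin{document}

\title[Ancient solutions of low entropy]{Ancient solutions of low entropy in three-dimensional Lagrangian mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an exact, almost calibrated ancient solution to Lagrangian mean curvature flow in $\C^3$ with entropy less than three is a special Lagrangian, a pair of planes or a translator. Below entropy two, the only zero-Maslov ancient solutions are planes and the Harvey--Lawson smoothings. Consequently a rational zero-Maslov flow in a Calabi--Yau $3$-fold has no singularity of density less than two. No hypothesis is placed on the blow-down. The main step is a complete list of the special Lagrangian cones in $\C^3$ of density at most two.
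\end{abstract}

\maketitle

\section{Introduction}

Singularities of zero-Maslov Lagrangian mean curvature flow (LMCF) have tangent flows which are unions of special Lagrangian cones, by a theorem of Neves \cite{Neves}. The way such a singularity forms is recorded by its Type II blow-ups, which are ancient solutions in $\C^n$. The programme of Thomas--Yau \cite{TY} and Joyce \cite{Joyce} therefore calls for a classification of ancient solutions, above all when $n=3$.

Lambert, Lotay and Schulze \cite{LLS} classified exact almost calibrated ancient solutions whose blow-down is a pair of transverse planes, and studied the Harvey--Lawson cone as a blow-down. Lotay, Schulze and Sz\'ekelyhidi \cite{LSS} showed that a blow-down consisting of two planes with different angles meeting in a line forces the flow to translate. They deduced that in $\C^2$ every such ancient solution of entropy less than three is special Lagrangian, a union of planes or a translator. This uses the fact that special Lagrangian cones in $\C^2$ are unions of planes. In $\C^3$ there are cones in families of every dimension \cite{CaM} and with links of arbitrarily large genus \cite{HK,HPO}, and the results of \cite{LLS,LSS,LiS} begin by prescribing the blow-down or tangent flow. Our main result requires only an entropy bound. Our conventions are given in Section \ref{sec:prelim}.

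\begin{theorem}\label{thm:three}
Let $(L_t)_{t<0}$ be an exact, almost calibrated ancient solution to LMCF in $\C^3$ with entropy less than $3$. Then one of the following holds:
\begin{itemize}
\item[(a)] $L_t$ is a static special Lagrangian;
\item[(b)] $L_t$ is a static union of two affine planes;
\item[(c)] $L_t$ is a translator.
\end{itemize}
\end{theorem}

Below entropy two there is an explicit list, and neither exactness nor the almost calibrated condition is needed.

\begin{theorem}\label{thm:two}
Let $(L_t)_{t<0}$ be a zero-Maslov ancient solution to LMCF in $\C^3$ with bounded Lagrangian angle and entropy less than $2$. Then $L_t$ is static and, up to rigid motions, is a plane or a Harvey--Lawson smoothing \eqref{eq:smoothing}. If it is exact, it is a plane.
\end{theorem}

The constant is sharp, since Lawlor necks have entropy two. For singularities we obtain the following.

\begin{cor}\label{cor:sing}
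Let $(L_t)_{0\le t<T}$ be a compact, rational, zero-Maslov solution to LMCF in a compact Calabi--Yau $3$-fold, and let $(x_0,T)$ be a singular point. Then the Gaussian density at $(x_0,T)$ is at least $2$. If it is less than $3$ and the flow is almost calibrated, then every Type II blow-up at $(x_0,T)$ is a special Lagrangian or a translator.
\end{cor}

Density two is the density of a Lawlor neck pinch; see \cite{SS} for examples in $\C^3$. All three results rest on the next theorem.

\begin{theorem}\label{thm:cones}
A special Lagrangian cone in $\C^3$ of density at most $2$ is a plane, a sum of two (possibly equal) planes, or a unitary image of the Harvey--Lawson cone \eqref{eq:HL}.
\end{theorem}

It has been conjectured that the Harvey--Lawson cone, of density $\pi/\sqrt3$, is the non-planar cone of least density; see \cite{BB}, and \cite{Haskins,WXZ} for related results. That lower bound would not suffice here. Theorems \ref{thm:three} and \ref{thm:two} require that \emph{no} cone has density between $\pi/\sqrt3$ and $2$.

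The last ingredient holds in all dimensions. It removes the restriction on $P_1\cap P_2$ from \cite[Theorem 1.1]{LSS}, which is necessary because planes in $\C^3$ can meet in a $2$-plane.

\begin{theorem}\label{thm:translator}
Let $(L_t)_{t<0}$ be an exact, almost calibrated ancient solution to LMCF in $\C^n$. If a blow-down consists of two multiplicity one planes $P_1,P_2$ with different Lagrangian angles, then $L_t$ is a translator or a static union of two affine planes.
\end{theorem}

Translators whose blow-down is two planes meeting in a line are studied further in \cite{Transl}. We do not attempt to list the special Lagrangians with entropy in $[2,3)$.

The paper is organised as follows. Section \ref{sec:prelim} collects known material. In Section \ref{sec:sep} we show that near a blow-down with two angles the flow separates into two sheets, refining an argument of Neves \cite{Neves}. Section \ref{sec:transl} proves Theorem \ref{thm:translator}. As in \cite{LSS} (see also \cite{CM}), we study the coordinate functions as solutions of the heat equation and produce a double point. The new feature is to normalise all the coordinates at once.

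Sections \ref{sec:genus}--\ref{sec:density} prove Theorem \ref{thm:cones}. An integral identity on the square of the link shows that the link is a sphere or a torus. A quadratic genus bound for pseudoholomorphic curves, which also involves the diagonal divisor, appears in \cite{Zhang}; we need an explicit constant. For tori we prove a parity theorem: the number of Laplace eigenvalues below $2$ is odd. Thus a non-flat torus has two more small eigenvalues than the flat one. We then show that this forces density greater than two. For this we use commutator sum rules in the tradition of \cite{HS,EHI} (compare \cite{WX}), and a conformal volume estimate of Bryant \cite{Bryant}, which was applied to the first eigenvalue in \cite{Kang}. The remaining results are deduced in Section \ref{sec:appl}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Ancient solutions}
An \emph{ancient solution} is a smooth family $(L_t)_{t<0}$ of proper Lagrangian immersions of a possibly disconnected manifold without boundary, moving by mean curvature, with finite entropy. Here, with
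\[
\Phi_{x_0,t_0}=(4\pi(t_0-t))^{-n/2}e^{-|x-x_0|^2/4(t_0-t)},\qquad \Phi=\Phi_{0,0},
\]
the \emph{entropy} $\Ent$ is the supremum of the integrals $\int_{L_t}\Phi_{x_0,t_0}$ over all $x_0$ and $t<t_0$. Finite entropy is equivalent to bounded area ratios.

All our flows are zero-Maslov, with a bounded Lagrangian angle $\theta$ satisfying $H=J\nabla\theta$ and $(\partial_t-\Delta)\theta=0$. The flow is \emph{almost calibrated} if $|\theta|\le\frac\pi2-\epsilon$ for a fixed $\epsilon>0$. It is \emph{exact} if the Liouville form has a primitive $\beta$ on $L_t$. In that case $|\nabla\beta|=|x^\perp|$, and $\beta$ can be chosen so that $\beta+2t\theta$ solves the heat equation \cite[Section 2]{LLS}. A \emph{translator} satisfies $H=V^\perp$ for a fixed vector $V\neq0$.

If $f$ solves the heat equation along the flow and has polynomial growth, Huisken's formula \cite{Huisken} (see the appendix of \cite{LSS}) gives
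\begin{equation}\label{eq:mono}
\frac{d}{dt}\|f\|_t^2=-\int_{L_t}\Big(2|\nabla f|^2+f^2\Big|H-\frac{x^\perp}{2t}\Big|^2\Big)\Phi,\qquad \|f\|_t^2:=\int_{L_t}f^2\Phi .
\end{equation}
This applies to $1$, $\theta$ and the linear functions on $\C^n$.

An almost calibrated Lagrangian satisfies a Euclidean isoperimetric inequality with constant depending only on $n$ and $\epsilon$ \cite[Lemma 3.6]{LLS}. Hence
\begin{equation}\label{eq:vol}
\text{every intrinsic ball of radius $r$ in $L_t$ has volume at least $c(n,\epsilon)r^n$.}
\end{equation}

\subsection{Blow-downs}
A \emph{special Lagrangian cone} is a non-zero, dilation invariant special Lagrangian integral current without boundary. Its density is at least $1$, with equality only for a plane. For $\sigma_i\to\infty$ put $L^i_t=\sigma_i^{-1}L_{\sigma_i^2t}$, and let $\mu^i_t$ be its area measure.

\begin{theorem}[{\cite[Theorem 3.1 and Lemma 3.2]{LLS}}]\label{thm:LLS}
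Along a subsequence, there are special Lagrangian cones $C_1,\dots,C_N$, with mass measures $\mu_j$ and distinct angles $\ov\theta_j$, such that
\begin{equation}\label{eq:conv}
f(\theta)\mu^i_t\rightharpoonup\sum_j f(\ov\theta_j)\mu_j\qquad\text{for all }t<0,\ f\in C^2(\R).
\end{equation}
The set $\{\ov\theta_j\}$ is independent of the sequence. For all $a<b<0$ and $R>0$,
\begin{equation}\label{eq:small}
\int_a^b\int_{L^i_t\cap B_R}\big(|\nabla\theta|^2+|x^\perp|^2\big)\to0 .
\end{equation}
\end{theorem}

The sum of the densities of the $C_j$ equals $\lim_{t\to-\infty}\int_{L_t}\Phi_{x_0,t_0}$ for any centre. So it is the same for all blow-downs, and it is at most $\Ent$. If $N=1$, then $\|\theta-\ov\theta_1\|_t$ is non-increasing and tends to zero along $t=-\sigma_i^2$. Therefore (cf.\ \cite[Proposition 4.5]{LLS})
\begin{equation}\label{eq:static}
N=1\quad\Longrightarrow\quad L_t\text{ is a static special Lagrangian.}
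\end{equation}

\subsection{The Harvey--Lawson cone}
The cone
\begin{equation}\label{eq:HL}
C_{HL}=\{|z_1|=|z_2|=|z_3|,\ z_1z_2z_3\ge0\}
\end{equation}
of \cite{HL} has as its link a flat torus of area $4\pi^2/\sqrt3$. It is the blow-down of the smooth special Lagrangians
\begin{equation}\label{eq:smoothing}
\{|z_1|^2-a=|z_2|^2=|z_3|^2,\ z_1z_2z_3\ge0\},\qquad a>0 .
\end{equation}
These are not exact, since each contains a circle bounding a holomorphic disc.

\begin{theorem}[{Imagi \cite[Theorem 1.1]{Imagi}}]\label{thm:Imagi}
A special Lagrangian varifold in $\C^3$ without boundary which is asymptotic to $C_{HL}$ with multiplicity one is, up to a translation and a permutation of coordinates, $C_{HL}$ or one of \eqref{eq:smoothing}.
\end{theorem}

\section{Blow-downs with two angles}\label{sec:sep}

\begin{lem}\label{lem:sep}
Let $(L_t)_{t<0}$ be exact and almost calibrated. Suppose that $N=2$ in Theorem \ref{thm:LLS}, and that each $C_j$ has multiplicity one and is a plane or has a smooth connected link. Then, along a subsequence, there is a discrete set $\mathcal T\subset\R$ with the following property. For each $R>0$ and each compact interval $I\subset(-\infty,0)\setminus\mathcal T$, and for $i$ large, the part of the immersed flow $L^i$ in $B_R\times I$ is the disjoint union of two smooth flows $M^i_1,M^i_2$, and $M_j^i$ converges to $C_j$ as Radon measures at each time.
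\end{lem}

\begin{proof}
On $L^i$ regard $u=\beta+2t\theta$ as a function with values in $\R/2\pi\Z$. Let $\Psi$ be a smooth function of $(\theta,u)$ and let $\phi\in C_c^\infty(\C^n)$. Since $\theta$ and $u$ solve the heat equation, the time derivative of $\int_{L^i_t}\Psi\phi$ is bounded by a multiple of $\int(\rho+\rho^2)$ over the support of $\phi$, where $\rho=|\nabla\theta|+|x^\perp|$. By \eqref{eq:small} this derivative tends to zero in $L^1_{loc}(-\infty,0)$.

Pass to a subsequence and fix $t_0$ so that the inner integral in \eqref{eq:small} tends to zero at $t_0$ for all $R$. Let $g_j\geq 0$ be a smooth function equal to $1$ at $\ov\theta_j$ and $0$ at the other angle. For smooth $h\ge0$, the varifolds $g_j(\theta)h(u)\,|L^i_{t_0}|$ have first variation tending to zero. Any limit is stationary, with weight at most a multiple of $\mu_j$. By the constancy theorem \cite[41.1]{Simon}, its weight is $m_j(h)\mu_j$ for a constant $m_j(h)$.

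As $0<|\ov\theta_1-\ov\theta_2|<\pi$, the cone $C_j$ has a smooth point not on the other cone. Near this point the convergence is smooth by White's theorem \cite{White}, and $u$ subconverges to a constant $c_j$. Hence $m_j(h)=h(c_j)$. Together with the first paragraph, this gives
\begin{equation}\label{eq:joint}
\Psi(\theta,u)\mu^i_t\rightharpoonup\sum_j\Psi(\ov\theta_j,c_j)\mu_j,\qquad\text{locally uniformly in }t<0.
\end{equation}

Put $b_j(t)=c_j-2t\ov\theta_j\in\R/2\pi\Z$ and $\mathcal T=\{b_1=b_2\}$. Fix $\delta>0$. By \eqref{eq:joint}, the volume of the set in $L^i_t\cap B_{R+1}$ where $\beta$ is at distance at least $\delta/2$ from $\{b_1(t),b_2(t)\}$ tends to zero, uniformly for $t\in I$. On the other hand $|\nabla\beta|\le R+1$ in this ball. By \eqref{eq:vol}, for large $i$ the value of $\beta$ at \emph{every} point in $B_R\times I$ is within $\delta$ of $b_1(t)$ or $b_2(t)$. For small $\delta$ these alternatives are disjoint, and so define two open and closed subsets $M_1^i$ and $M^i_2$. Their limits are given by \eqref{eq:joint}.
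\end{proof}

If $C_j$ is a plane, White's theorem shows that $M^i_j$ converges smoothly in the interior of $B_R\times I$, including along the intersection with the other cone.

\section{Translating ancient solutions}\label{sec:transl}

Throughout this section we assume the hypotheses of Theorem \ref{thm:translator}. Every blow-down has the same two angles and total density two. So every blow-down is a pair of multiplicity one planes, which may depend on the sequence.

\subsection{Limits of solutions to the heat equation}
Let $\mathcal V$ be the space of real linear functions on $\C^n$, and let $\mathcal W=\Span(1,\theta)+\mathcal V$.

\begin{lem}\label{lem:heat}
Suppose that $L^i$ converges to $P_1\cup P_2$, and that $f_i\in\mathcal W$, regarded as functions on $L^i$, have $\|f_i\|_{-T}$ bounded. Then a subsequence converges, smoothly away from $P_1\cap P_2$, to a pair $f$ of solutions of the heat equation on $P_j\times(-T,0)$. For $-T<t<0$,
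\[
\lim_{i\to\infty}\|f_i\|_t^2=\|f\|_t^2=\sum_{d\ge0}a_d|t|^d ,
\]
where $a_d\geq 0$ is the squared norm at $t=-1$ of the component of $f$ which is homogeneous of degree $d$.
\end{lem}

\begin{proof}
The convergence, and local uniform bounds for $f_i$, are \cite[Proposition 3.7]{LSS}, which allows any intersection of dimension less than $n$. It remains to rule out loss of norm at infinity. Write $Y=H-x^\perp/2t$. The divergence theorem applied to $f_i^2\Phi x$ gives
\[
\frac1{2|t|}\int f_i^2|x|^2\Phi=\int\big(nf_i^2+2f_i\langle x,\nabla f_i\rangle+f_i^2\langle Y,x\rangle\big)\Phi .
\]
By Cauchy--Schwarz and \eqref{eq:mono}, $\iint f_i^2|x|^2\Phi$ and $\iint|\nabla f_i|^2\Phi$ are bounded on compact time intervals. Hence $\|f_i\|^2_t\to\|f\|^2_t$ in the sense of distributions in $t$. The bounds pass to $f$ and justify its expansion in Hermite polynomials. This gives the series, which is continuous in $t$. As the functions $\|f_i\|_t$ are monotone, they converge at every $t$.
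\end{proof}

\subsection{Proof of Theorem \ref{thm:translator}}
Suppose that $\ell=a+b\theta$ on the whole flow, with $0\ne\ell\in\mathcal V$. If $b\neq0$, then $H=b^{-1}(JD\ell)^\perp$ and we have a translator. If $b=0$, then $JD\ell$ is everywhere tangent and the flow splits off a line. The hypotheses, and the lemmas above, pass to the other factor, even when it is a flow of curves. After finitely many such splittings we may therefore assume that there is no such relation.

For $f\in\mathcal W$ put $N_f(k)=\|f\|_{-4^k}$. This is non-decreasing in $k$, and it is a norm on $\mathcal W$ for large $k$.

\smallskip
\noindent\textbf{Step 1.} \emph{For $\gamma\in(0,1)$ there is $k_0(\gamma)$ such that, for $k\ge k_0$ and $f\in\mathcal W$, if $N_f(k+1)\ge2^\gamma N_f(k)$ then $N_f(k+2)\ge2^\gamma N_f(k+1)$.}

Otherwise, normalise a sequence of counterexamples by $N_f(k+1)=1$ and rescale by $2^{-k}$. Lemma \ref{lem:heat} gives a limit with $\sum a_d\le4^{-\gamma}$, $\sum a_d4^d=1$ and $\sum a_d16^d\le4^\gamma$. Then $\sum a_d(4^d-4^\gamma)^2\le0$, which is impossible.

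\smallskip
\noindent\textbf{Step 2.} \emph{For $\gamma\in(0,1)$ and $k$ large, $N_f(k+1)\ge2^\gamma N_f(k)$ for all $f\in\mathcal V$.}

Let $\mathcal W_0\subset\mathcal W$ be the subspace on which $N_f(k)=O(2^{\gamma k})$, and fix $\gamma'\in(\gamma,1)$. By Step 1, $N_f(k+1)\le2^{\gamma'}N_f(k)$ for all $f\in\mathcal W_0$ and $k\ge k_0(\gamma')$. So orthonormal bases of $\mathcal W_0$ at the times $-4^k$ subconverge, after rescaling, to orthonormal ancient solutions on a pair of planes with $a_d=0$ for $d\ge1$. These are constant on each plane. Hence $\dim\mathcal W_0\le2$, and $\mathcal W_0=\Span(1,\theta)$.

Each non-zero $f\in\mathcal V$ therefore satisfies $N_f(k+1)>2^\gamma N_f(k)$ for some $k\ge k_0(\gamma)$. This is an open condition on $f$. The claim follows from Step 1 and the compactness of the unit sphere of $\mathcal V$.

\smallskip
\noindent\textbf{Step 3.} \emph{Normalising the coordinates.}

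Let $G(k)$ be the Gram matrix at time $-4^k$ of a fixed basis of $\mathcal V$. Its entries are $O(4^k)$, so there are $k_i\to\infty$ with
\[
\det G(k_i+2)/\det G(k_i)\le16^{2n}+o(1).
\]
By Step 2, all $2n$ eigenvalues of $G(k_i+2)$ relative to $G(k_i)$ are at least $16-o(1)$. Hence they all tend to $16$.

Rescale by $2^{-k_i}$, and let $F_i:\C^n\to\R^{2n}$ be a linear isomorphism whose components are orthonormal on $L^i_{-1}$. By Lemma \ref{lem:heat} the components subconverge on a blow-down $P_1\cup P_2$, for $-16<t<0$, to functions orthonormal at $t=-1$. Each limit has $\sum a_d=1$, $\sum a_d4^d\ge4$ and $\sum a_d16^d\le16$. So $\sum a_d(4^d-4)^2\le0$, and the limit is linear on each plane. Thus $F_i$ converges to a pair of linear maps $T_j:P_j\to\R^{2n}$. By orthonormality, the map
\begin{equation}\label{eq:iso}
P_1\times P_2\to\R^{2n},\qquad(p,q)\mapsto T_1p-T_2q
\end{equation}
is an isomorphism.

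\smallskip
\noindent\textbf{Step 4.} \emph{A double point.}

Apply Lemma \ref{lem:sep} with $I\subset(-16,0)$. The sheets $M^i_j$ converge smoothly to $P_j$. The functions $F_i$ are locally bounded solutions of the heat equation on them, so they converge smoothly to $T_j$. At an interior time of $I$, the map $(p,q)\mapsto F_i(p)-F_i(q)$ on $M_1^i\times M_2^i$ is then $C^1$-close to \eqref{eq:iso}, and has a zero for large $i$. As $F_i$ is injective, the two sheets meet.

So the flow has a point $(x_0,t_0)$ of Gaussian density at least two, which is the density at $-\infty$. By the monotonicity formula, the flow is self-similarly shrinking about this point for $t<t_0$. Being smoothly immersed at $t_0$, it is the union of its two tangent planes there. On each component, the affine functions vanishing on the plane continue to vanish for $t>t_0$, by \eqref{eq:mono}. Hence $L_t$ is a static pair of planes. \qed

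\section{The genus of the link}\label{sec:genus}

From now until Section \ref{sec:appl}, $\Si\subset S^5$ is a closed, connected, embedded surface whose cone is special Lagrangian of phase zero. We write $g$ for its genus and $4\pi\Theta$ for its area, so that $\Theta$ is the density of the cone. Linear functions on $\Si$ satisfy $\Delta f=-2f$.

\begin{prop}\label{prop:genus}
If $\Si$ is not a great sphere, then $g<\frac12(\Theta-1)(3\Theta-2)$. In particular $g\le1$ if $\Theta\le2$.
\end{prop}

\subsection{Pairs of tangent planes}
For $(p,q)\in\Si\times\Si$ put $x=\langle p,q\rangle$. Choose oriented orthonormal frames $e_1,e_2$ at $p$ and $e_1',e_2'$ at $q$, parallel at the points in question. Set $D=e_1-\iu e_2$, $D'=e_1'-\iu e_2'$ and
\[
a=Dx,\qquad b=D'x,\qquad m=\tfrac12D\ov{D'}x,\qquad n=\tfrac12DD'x .
\]
Then
\begin{equation}\label{eq:rules}
\ov Dx=\bar a,\quad \ov Da=-2x,\quad \ov Db=2\bar m,\quad \ov D\bar b=2\bar n,\quad \ov Dm=-\bar b,\quad \ov Dn=-b .
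\end{equation}
On the set $|x|<1$, which has full measure, write
\[
v=s^2=\tfrac12(1-x),\qquad c^2=1-v,\qquad S=2sc,\qquad w=c^2/s^2,
\]
with $s,c>0$. Put $\hat a=a/S$, $\hat b=b/S$, $\sigma=1-|\hat a|^2$ and $\sigma'=1-|\hat b|^2$. Both $\sigma$ and $\sigma'$ lie in $[0,1]$, and they are $O(|p-q|^2)$ near the diagonal. Define $A$ and $B$ by
\[
cA=m+\frac{a\bar b}{4v},\qquad sB=n-\frac{ab}{4(1-v)} .
\]

The special Lagrangian condition enters only through the following identity.

\begin{lem}\label{lem:AB}
$|A|^2+|B|^2=\sigma\sigma'$.
\end{lem}

\begin{proof}
The matrix $M$ of inner products between $(p,e_1,e_2)$ and $(q,e_1',e_2')$ is $\Ree\mathsf U$ for some $\mathsf U\in\mathrm{SU}(3)$. With $r=\Ree\tr(\mathsf U^T\mathsf U)$ we have $|M|^2=\frac12(3+r)$ and $\det M=\frac18\det(1+\mathsf U^T\mathsf U)=\frac14(1+r)$. Hence $|M|^2=1+2\det M$, that is,
\[
x^2+|a|^2+|b|^2+2|m|^2+2|n|^2=1+2x(|m|^2-|n|^2)-2\Ree(\bar abm-\bar a\bar bn).
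\]
Completing the squares in $m$ and $n$ gives $S^2(|A|^2+|B|^2)=S^2\sigma\sigma'$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:genus}}
Let $G=-\log(1-x)$, $e=w\sigma$ and $e'=w\sigma'$. Off the diagonal,
\[
\Delta_pG=1-e,\qquad\Delta_qG=1-e',\qquad D\ov{D'}G=cA/v .
\]
In holomorphic coordinates near the diagonal, Taylor's theorem gives $1-x=|z-z'|^2e^{-\psi}$ with $\psi\in C^{1,1}$. Thus $1-x$ is the squared norm of the canonical section of the line bundle of the diagonal, for a $C^{1,1}$ Hermitian metric. Its Chern form is the bounded form $\frac{\iu}{2\pi}\partial\bar\partial G$. The diagonal meets each slice once and has self-intersection $2-2g$, so
\[
\int_\Si(1-e)\,dp=4\pi,\qquad\iint\Big((1-e)(1-e')-\frac wv|A|^2\Big)=16\pi^2(1-g).
\]
By Lemma \ref{lem:AB}, $\frac wv|A|^2-ee'=w\sigma\sigma'-\frac wv|B|^2$. Therefore
\begin{equation}\label{eq:adj}
\iint w\sigma=16\pi^2\Theta(\Theta-1),\qquad
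\iint\Big(w\sigma\sigma'-\frac wv|B|^2\Big)=16\pi^2\big(g-(\Theta-1)^2\big).
\end{equation}

We now find a divergence which compares these two integrals. Put
\[
U=-S^{-2}\Ree(\bar abA),\quad V=-S^{-2}\Ree(\bar a\bar bB),\quad T=\sigma|\hat b|^2-cU+sV,\quad\tau=|\hat a\hat b|^2 .
\]
The definitions and \eqref{eq:rules} give
\begin{gather*}
|m|^2=c^4\tau+2c^3U+c^2|A|^2,\qquad|n|^2=s^4\tau-2s^3V+s^2|B|^2,\\
K:=\Ree\ov D(|b|^2a)=-2S^2\big(x|\hat b|^2+x\tau+cU+sV\big).
\end{gather*}
Hence
\begin{align*}
\Ree\ov D(cbA)&=2|m|^2-|b|^2+\frac K{4v}+\frac{|ab|^2}{8v^2}=2c^2(|A|^2-T),\\
\Ree\ov D(s\bar bB)&=2|n|^2-|b|^2-\frac K{4(1-v)}+\frac{|ab|^2}{8(1-v)^2}=2s^2(|B|^2-T).
\end{align*}

The quantity $\xi=cbA/v-ws\bar bB$ represents a vector field in the variable $p$, with divergence $\Ree\ov D\xi$. It extends smoothly across $x=-1$, and it is $O(|p-q|)$ at the diagonal. So its divergence integrates to zero. Using $\ov Dv=-\bar a/2$ and Lemma \ref{lem:AB}, we find
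\begin{equation}\label{eq:div}
\tfrac12\Ree\ov D\xi=w(2\sigma\sigma'-\sigma)-w|B|^2+(1-v)(T-|B|^2).
\end{equation}
Combining \eqref{eq:adj} and \eqref{eq:div},
\begin{equation}\label{eq:identity}
16\pi^2\Big(\frac{(\Theta-1)(3\Theta-2)}2-g\Big)=\iint\Big(\frac{(1-v)^2(2+v)}{2v^2}|B|^2+\frac{1-v}2\,T\Big).
\end{equation}
The functions $U$ and $V$ are symmetric in $p$ and $q$. So under the integral we may replace $T$ by $\widetilde T=Z-cU+sV$, where
\[
Z=\tfrac12\big(\sigma|\hat b|^2+\sigma'|\hat a|^2\big)\ge|\hat a\hat b|\sqrt{\sigma\sigma'}\ge|\hat a\hat b|\,(c|A|+s|B|).
\]
Thus $\widetilde T\ge0$, and \eqref{eq:identity} is non-negative.

If it vanishes, then $B=0$ and $Z=cU\le cZ$, so $Z=0$. Then $\sigma+\sigma'=2\sigma\sigma'$, and integrating \eqref{eq:div} gives $\iint w\sigma=0$. Hence $\Theta=1$ and $\Si$ is a great sphere. \qed

\section{Special Legendrian tori}\label{sec:tori}

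The second fundamental form of $\Si$ is encoded by a holomorphic cubic differential; see \cite{Haskins}. If $g=0$ this vanishes, and $\Si$ is a great sphere. Suppose now that $\Si=\C/\Gamma$. The differential is then a non-zero constant multiple of $dz^3$. After rescaling $z$, the metric is $2W|dz|^2$ with $W=e^u$, and the Gauss equation is
\begin{equation}\label{eq:Tz}
u_{z\bar z}=e^{-2u}-e^u .
\end{equation}
If $\Si$ is flat then $u=0$, and by the fundamental theorem of submanifolds its cone is a unitary image of $C_{HL}$.

Let $0=\lambda_0<\lambda_1\le\cdots$ be the eigenvalues of $-\Delta=-2W^{-1}\partial\bar\partial$, and let $n_0$ be the number of them which are less than $2$. The aim of this section is the following.

\begin{prop}\label{prop:count}
If the torus $\Si$ is not flat, then $n_0$ is odd and at least $3$. Moreover $\lambda_{n_0+5}\le2$ and $\lambda_{16}\le6$.
\end{prop}

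\subsection{A third order symmetry}
Put $q=-(u_{zz}+u_z^2)$ and
\[
\mathcal H=-(\partial\bar\partial+W),\qquad\cL=\partial^3+q\partial,\qquad\cL'=\partial^3+\partial\circ q .
\]
The operator $\mathcal H$ has $n_0$ negative eigenvalues. The operator $\cL$ is the one from the Novikov--Veselov hierarchy \cite{VN}, and $-\cL'$ is its transpose for the flat measure.

\begin{lem}\label{lem:Lax}
We have $\mathcal H\cL=\cL'\mathcal H$. If $\mathcal Hf=0$, then $\ov\cL\cL f=-f$.
\end{lem}

\begin{proof}
By \eqref{eq:Tz}, $q_{\bar z}=3W_z$, and by definition $W_{zz}=-qW$. Expanding $\mathcal H\cL f-\cL'\mathcal Hf$ and using the first identity leaves $(W_{zz}+qW)_zf=0$.

For the second claim, note that $\cL=e^{-u}\partial\, e^{2u}\partial\, e^{-u}\partial$. If $\mathcal Hf=0$ and $r=f_{zz}-u_zf_z$, then
\[
r_{\bar z}=-e^{-2u}f_z,\qquad\cL f=r_z+u_zr,\qquad(\cL f)_{\bar z}=-Wr .
\]
Hence $\ov\cL\cL f=e^{-u}f_{z\bar z}=-f$.
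\end{proof}

\subsection{Parity}
We show that $n_0$ is odd by deforming $\mathcal H$ along a path of real operators whose determinant cannot change sign. The use of large imaginary quasi-momentum goes back to Thomas \cite{Thomas}.

Let $\gamma_0$ be a primitive vector of the lattice $\Gamma^*$ of frequencies, and let $\mathbf e=\gamma_0/|\gamma_0|$. Let $\ell$ be a real linear function on $\C$ with unit gradient orthogonal to $\mathbf e$. For $t\in\R$ and an operator $P$, write $P_t=e^{-t\ell}Pe^{t\ell}$. This acts on $\Gamma$-periodic functions. On real functions, $(1-\partial\bar\partial)^{-1}\mathcal H_t$ is a compact perturbation of the identity. When it is invertible, let $\varepsilon(t)=\pm1$ be its Leray--Schauder index, that is, $-1$ to the number of its negative real eigenvalues.

\smallskip
\noindent\textbf{Step 1.} \emph{$\varepsilon(t)=-1$ for some $t>0$.}

On the Fourier mode of frequency $\gamma$, the operator $(-\partial\bar\partial)_t$ has eigenvalue $\frac14(|\gamma|^2-t^2-2\iu t\langle\gamma,\nabla\ell\rangle)$. Its modulus is $\frac14|\gamma-t\mathbf e||\gamma+t\mathbf e|$. For $t=(k+\frac12)|\gamma_0|$ this is at least a fixed multiple of $t$. So, for large $k$, the potential $W$ can be deformed to zero through invertible operators. For the free operator, the modes $\pm\gamma\ne0$ have conjugate eigenvalues and the constant mode has a negative one. Hence $\varepsilon(t)=-1$.

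By the analytic Fredholm theorem, $\mathcal H_t$ is invertible outside a discrete set of $t$.

\smallskip
\noindent\textbf{Step 2.} \emph{$\varepsilon$ does not change at any exceptional value $t_0$.}

Let $K$ be the real kernel of $\mathcal H_{t_0}$. By Lemma \ref{lem:Lax}, $\cL_{t_0}$ preserves $K\otimes\C$ and has inverse $-\ov\cL_{t_0}$ there. Consider the real operators
\[
R=e^{\iu\alpha}\cL+e^{-\iu\alpha}\ov\cL,\qquad R'=e^{\iu\alpha}\cL'+e^{-\iu\alpha}\ov{\cL'} .
\]
The eigenvalues of $R_{t_0}$ on $K$ are $\mu-\mu^{-1}$, where $\mu$ runs over the eigenvalues of $e^{\iu\alpha}\cL_{t_0}$. Such a number is real only when $\mu$ is real. Fix $\alpha$ so that none of them is real.

Choose a closed complement $E$ to $K$, and a complement $K'$ to the image of $\mathcal H_{t_0}$. Let $\rho$ be the projection to $K$ along $E$. For $t$ near $t_0$, let $\pi_t$ be the projection to $K'$ along $\mathcal H_tE$. For $f\in K$, let $\iota_tf$ be the unique element of $f+E$ which $\mathcal H_t$ maps into $K'$. Put
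\[
h_t=\mathcal H_t\iota_t:K\to K',\qquad r_t=\rho R_t\iota_t:K\to K,\qquad r_t'=\pi_tR'_t:K'\to K' .
\]
These depend continuously on $t$. The map $h_t$ is the Schur complement, so $\varepsilon(t)$ is a fixed sign times the sign of $\det h_t$. Since $\pi_t\mathcal H_t=h_t\rho$ and $\mathcal H_tR_t=R'_t\mathcal H_t$, we have
\[
h_tr_t=r_t'h_t .
\]

For $t\ne t_0$ the maps $r_t$ and $r'_t$ are conjugate. By continuity they have the same characteristic polynomial at $t_0$ as well. So neither has a real eigenvalue for $t$ near $t_0$. They define complex structures $j_t$ on $K$ and $j'_t$ on $K'$, acting as $\pm\iu$ on the generalised eigenspaces for the upper and lower half-planes. These depend continuously on $t$, and $h_t$ is complex linear. Hence $\det h_t>0$ for the complex orientations, on both sides of $t_0$.

\smallskip
\noindent\textbf{Step 3.} \emph{$\varepsilon(t)=(-1)^{n_0}$ for small $t\neq0$.}

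At $t_0=0$ the operator $\mathcal H$ is self-adjoint, and we take $K'=K$ and $E=K^\perp$. Then $\varepsilon(t)=(-1)^{n_0}\operatorname{sign}\det h_t$, with $h_t$ viewed as an endomorphism of $K$. Since $R'=-R^T$, we have $r'_0=-r_0^T$, and so $j_0'=-j_0^T$. The positive definite map $1+j_0^Tj_0$ intertwines $j_0$ with $-j_0^T$. So the two complex orientations agree, and $\det h_t>0$.

\smallskip
These three steps show that $n_0$ is odd.

\subsection{Proof of Proposition \ref{prop:count}}
A minimal torus in a unit sphere with $\lambda_1=2$ is flat \cite{MR,EI}. Hence $n_0\ge2$, and so $n_0\ge3$ by parity.

If a linear function vanished on $\Si$, the cone would split off a line. Being smooth away from $0$, it would then be a plane. So the eigenvalue $2$ has multiplicity at least $6$, and $\lambda_{n_0+5}\le2$.

For a trace-free Hermitian matrix $\mathsf A$, the function $\langle\mathsf Az,z\rangle$ is harmonic on any minimal Lagrangian. It therefore restricts to an eigenfunction on $\Si$ with eigenvalue $6$. If these restrictions span an $8$-dimensional space, then there are at least $3+6+8$ eigenvalues in $[0,6]$, and we are done.

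If the restriction vanishes for some $\mathsf A\ne0$, then $\iu\mathsf Az$ is a non-zero Killing field of $\Si$. Killing fields are translations preserving $u$. As $u$ is not constant, they form a line and generate a circle action. So in this case there are at least $3+6+7=16$ eigenvalues in $[0,6]$, and it suffices to show that their number is odd. Eigenfunctions of non-zero weight for the circle come in pairs, so we count the invariant ones.

These solve $f''=-\frac\lambda2Wf$ on a circle, where $u''=e^{-2u}-e^u$. The function $u$ is symmetric about its critical points, which divide the circle into $2k$ congruent intervals. The first integral $(u')^2=3C-e^{-2u}-2e^u$ gives $W''=-3W(W-C)$. Thus $W-C$ is an eigenfunction with eigenvalue $6$ and exactly $2k$ zeros. On one of the intervals, integration by parts gives
\[
\int\big((W'')^2-3W(W')^2\big)=3\int(W')^2(W-C)=-\frac13\int\frac{(W')^4}{W^2}<0 .
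\]
Since $W'$ vanishes at the endpoints, the first Dirichlet eigenvalue of the interval is less than $6$. By odd reflection we get a second periodic eigenfunction with $2k$ zeros, whose eigenvalue is less than $6$. By Sturm's oscillation theorem, exactly $2k+1$ invariant eigenvalues lie in $[0,6]$. \qed

\section{Eigenvalues and density}\label{sec:density}

We now show that the eigenvalues found in Proposition \ref{prop:count} force $\Theta>2$. All decimals in this section are exact unless they are stated as bounds.

\begin{prop}\label{prop:weyl}
Let $F(\lambda)=0.2806-0.0616\lambda+0.0036\lambda^2$. Every closed minimal surface of area $4\pi\Theta$ in a unit sphere satisfies
\[
\sum_{\lambda_j\le6}F(\lambda_j)\le\Theta .
\]
\end{prop}

The function $F$ is positive and decreasing on $[0,6]$, with $F(2)=0.1718$ and $F(6)=0.0406$. For a great sphere the left-hand side is $0.999$.

\subsection{Sum rules}
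Let $X$ be the position vector and $(f_j)$ a real orthonormal basis of eigenfunctions. Put $P_{jk}=|\int Xf_jf_k|^2$, which is symmetric in $j$ and $k$. Since $-\Delta(Xf_j)=(\lambda_j+2)Xf_j-2\nabla f_j$ and $X\perp\nabla f_j$, we have
\begin{equation}\label{eq:sum}
\sum_kP_{jk}=1,\qquad\sum_kP_{jk}(\lambda_k-\lambda_j)=2,\qquad\sum_kP_{jk}(\lambda_k-\lambda_j)^2=4\lambda_j+4 .
\end{equation}
In particular $\sum_kP_{jk}Q(\lambda_j,\lambda_k)=0$, where
\[
Q(\lambda,\mu)=(\lambda-\mu)^2-2(\lambda+\mu).
\]
The $m$-fold commutator of $\Delta$ with $X$ has order $m$, so also
\begin{equation}\label{eq:moments}
\sum_kP_{jk}(\lambda_k-\lambda_j)^{2m}\le C_m(1+\lambda_j)^m .
\end{equation}

For $\lambda=\nu(\nu+1)$ with $\nu>0$, define
\[
\kappa(\lambda)=\frac1{2\lambda}-\sum_{k\ge0}\frac{(-1)^k}{(\nu+1+k)^2}.
\]

\begin{lem}\label{lem:kappa}
For $\lambda,\mu>2$ the following hold.
\begin{itemize}
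\item[(a)] $0\le\kappa(\lambda)-\dfrac1{2\lambda(\lambda+2)}\le\dfrac2{\lambda^2(\lambda+2)^2}$.
\item[(b)] $0\le\dfrac{\kappa(\lambda)-\kappa(\mu)}{\mu-\lambda}\le\dfrac{\lambda+\mu}{2\lambda^2\mu^2}$.
\item[(c)] $Q(\lambda,\mu)\Big(\kappa(\lambda)+\kappa(\mu)-\dfrac1{\lambda\mu}\Big)\ge0$.
\end{itemize}
\end{lem}

\begin{proof}
We use the classical formula
\[
\sum_{k\ge0}\frac{(-1)^k}{s+k+\frac12}=\int_0^\infty\frac{s\operatorname{sech}\pi\tau}{s^2+\tau^2}\,d\tau .
\]
Differentiate at $s=\nu+\frac12$ and integrate by parts. The series in the definition of $\kappa$ becomes $\int(\lambda+y)^{-1}dm$, where $y=\tau^2+\frac14$ and $dm=-\tau(\operatorname{sech}\pi\tau)'d\tau$. The integrals of $1,\tau^2,\tau^4,\tau^6$ against $dm$ are $\frac12,\frac38,\frac{25}{32},\frac{427}{128}$. Hence $2y\,dm$ is a probability measure, for which $y$ has mean $2$ and variance $4$, and
\[
\kappa(\lambda)=\frac12\,\mathbb E\Big[\frac1{\lambda(\lambda+y)}\Big].
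\]
Part (a) follows by expanding $(\lambda+y)^{-1}$ about $y=2$. Part (b) follows from the inequality $(\lambda+\mu+y)\lambda\mu\le(\lambda+\mu)(\lambda+y)(\mu+y)$.

The roots of $Q(\lambda,\cdot)$ are $(\nu-1)\nu$ and $(\nu+1)(\nu+2)$. By the definition of $\kappa$, the second factor in (c) vanishes at both. By the integral formula, this factor is a convex function of $1/\mu$. So it has the same sign as $Q$.
\end{proof}

Put
\[
\varphi(\lambda,\mu)=\frac12\Big(\frac{\mu+2-\lambda}\mu+\kappa(\mu)Q(\lambda,\mu)\Big).
\]

\begin{lem}\label{lem:flux}
$\displaystyle\sum_{\lambda_j\le6<\lambda_k}P_{jk}\,\varphi(\lambda_j,\lambda_k)\le\Theta$.
\end{lem}

\begin{proof}
Write $\varphi_{jk}=\varphi(\lambda_j,\lambda_k)$. By \eqref{eq:sum}, $\sum_jP_{jk}\varphi_{jk}=0$ for each $k$ with $\lambda_k>6$. For $\lambda,\mu>6$, Lemma \ref{lem:kappa}(c) gives
\[
\varphi(\lambda,\mu)+\varphi(\mu,\lambda)=\tfrac12Q(\lambda,\mu)\big(\kappa(\lambda)+\kappa(\mu)-(\lambda\mu)^{-1}\big)\ge0 .
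\]
With $\omega(\lambda)=\lambda^{-1}+\lambda^{-2}$, Lemma \ref{lem:kappa}(b) and $Q\ge-2(\lambda+\mu)$ give
\[
\frac{\varphi(\lambda,\mu)-\varphi(\mu,\lambda)}{\mu-\lambda}=\frac12\Big(\frac{\lambda+\mu-2}{\lambda\mu}+Q\,\frac{\kappa(\mu)-\kappa(\lambda)}{\mu-\lambda}\Big)\le\frac{\omega(\lambda)+\omega(\mu)}2 .
\]

Let $\chi_k=e^{-\epsilon\lambda_k}$, so that $0\le(\chi_j-\chi_k)(\lambda_k-\lambda_j)\le\frac\epsilon2(\chi_j+\chi_k)(\lambda_k-\lambda_j)^2$. Multiply the identity $\sum_jP_{jk}\varphi_{jk}=0$ by $\chi_k$, sum over $\lambda_k>6$, and symmetrise the terms with $\lambda_j>6$. All sums converge absolutely by \eqref{eq:moments}. We obtain
\begin{align*}
\sum_{\lambda_j\le6<\lambda_k}\chi_kP_{jk}\varphi_{jk}&\le\frac14\sum_{\lambda_j,\lambda_k>6}P_{jk}(\chi_j-\chi_k)(\varphi_{jk}-\varphi_{kj})\\
&\le\frac\epsilon8\sum_{\lambda_j>6}\chi_j\sum_{\lambda_k>6}P_{jk}(\lambda_k-\lambda_j)^2\big(\omega(\lambda_j)+\omega(\lambda_k)\big).
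\end{align*}
Fix $\delta\in(0,1)$. By \eqref{eq:moments} with $m=3$, the terms with $\lambda_k<(1-\delta)\lambda_j$ contribute $O(\lambda_j^{-1})$ to the inner sum. By \eqref{eq:sum}, the inner sum is therefore at most $8+o(1)$ as $j\to\infty$. Weyl's law gives $\epsilon\sum_j\chi_j\to\Theta$ as $\epsilon\to0$, and the lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{prop:weyl}}
Let
\[
p(\lambda,\mu)=0.1563-0.008(\lambda+\mu)+0.0006\lambda\mu .
\]
By \eqref{eq:sum}, $\sum_kP_{jk}(\lambda_k-\lambda_j)p(\lambda_j,\lambda_k)=F(\lambda_j)$. Sum this over $\lambda_j\le6$. The terms with $\lambda_k\le6$ cancel by antisymmetry. By Lemma \ref{lem:flux} it is enough to prove that
\begin{equation}\label{eq:cert}
\varphi(\lambda,\mu)\ge(\mu-\lambda)p(\lambda,\mu)\qquad\text{for }0\le\lambda\le6<\mu .
\end{equation}

Twice the difference of the two sides is quadratic in $\lambda$. We write it as $d_0(1-t)^2+2d_1t(1-t)+d_2t^2$ with $t=\lambda/6$, and show that each $d_i\geq0$. With $\eta=\kappa(\mu)-\frac1{2\mu(\mu+2)}$,
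\[
d_0=g_0+\eta\mu(\mu-2),\qquad d_1=g_1+\eta(\mu^2-8\mu-6),\qquad d_2=g_2+\eta(\mu-2)(\mu-12),
\]
where
\begin{align*}
g_0&=1.5+\tfrac2\mu-\tfrac2{\mu+2}-0.3126\mu+0.016\mu^2,\\
g_1&=2.4378-\tfrac5{2\mu}-\tfrac7{2(\mu+2)}-0.3126\mu+0.0124\mu^2,\\
g_2&=2.7996+\tfrac2\mu-\tfrac{14}{\mu+2}-0.2694\mu+0.0088\mu^2 .
\end{align*}
Expand $g_i$ about $\mu=10+i$, writing $s=\mu-10-i$ and using the identity $\frac1{a+s}=\frac1a-\frac s{a^2}+\frac{s^2}{a^2(a+s)}$. This gives $g_i=a_i+b_is+c_i(\mu)s^2$, where for $\mu\ge6$:
\[
\begin{array}{c|c|c|l}
i&a_i&b_i&\qquad c_i(\mu)\\\hline
0&>0.007&|b_0|<0.002&0.016+\frac1{50\mu}-\frac1{72(\mu+2)}\ge0.016\\[2pt]
1&>0.003&|b_1|<0.002&0.0124-\frac5{242\mu}-\frac7{338(\mu+2)}\ge0.006\\[2pt]
2&>0.0006&-0.0007<b_2<0&0.0088+\frac1{72\mu}-\frac1{14(\mu+2)}\ge0.002
\end{array}
\]
(The functions $c_1$ and $c_2$ are increasing.) Comparing discriminants, each $g_i$ is positive. As $\eta\ge0$, it remains to consider the ranges where the coefficient of $\eta$ is negative. There we use Lemma \ref{lem:kappa}(a).

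For $d_1$ this requires $\mu<8.7$. Then $|s|>2.3$, so $g_1>0.03$, while the $\eta$-term is at least $-0.016$.

For $d_2$ it requires $\mu<12$. Then $g_2\ge0.0006+0.002s^2$, and the $\eta$-term is at least $-2|s|(\mu-2)\mu^{-2}(\mu+2)^{-2}$. For $8\le\mu<12$ this is at least $-0.0019|s|$, and $0.0019^2<4\cdot0.0006\cdot0.002$. For $6<\mu<8$ it is at least $-0.0035|s|$, and $|s|>4$. In both cases $d_2>0$. This proves \eqref{eq:cert}. \qed

\subsection{The first two eigenvalues}
Propositions \ref{prop:count} and \ref{prop:weyl} give $\Theta\geq1.9798$ for a non-flat torus. To pass $2$ we need to keep $\lambda_1$ and $\lambda_2$ from both being close to $2$.

\begin{lem}\label{lem:Hersch}
Suppose that a Riemannian torus has area $4\pi\Theta$ with $\Theta\ge1.9798$, and that $\lambda_2\le2\le\lambda_3$. Then $\delta:=\lambda_1^{-1}+\lambda_2^{-1}-1>0.137$.
\end{lem}

\begin{proof}
The torus is conformal to $\C/\langle1,a+\iu b\rangle$ with $0\le a\le\frac12$, $b>0$ and $a^2+b^2\ge1$. Put $r=a^2+b^2-a$ and $(c_1,c_2,c_3)=b^{-1}(r,1-a,a)$. Then $\sum_{j<k}c_jc_k=1$, so $Y:=c_1+c_2+c_3\ge\sqrt3$ and $3c_1c_2c_3\le1/Y$. The Montiel--Ros embedding \cite{MR}
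\[
\psi(x+\iu y)=Y^{-1/2}\big(\sqrt{c_1}\,e^{2\pi\iu y/b},\ \sqrt{c_2}\,e^{2\pi\iu(x-ay/b)},\ \sqrt{c_3}\,e^{2\pi\iu(x+(1-a)y/b)}\big)\in S^5
\]
is homothetic, with area $4\pi^2/Y$. Its squared frequencies are $4\pi^2(Y-c_j)/b$, so its Willmore energy $\int(1+|\vec h|^2)$, where $\vec h$ is the average mean curvature vector in $S^5$, is
\[
\mathcal E=\pi^2(Y+3c_1c_2c_3)\le\pi^2(Y+Y^{-1}).
\]
Bryant \cite[Theorem 2, Remark 5 and Appendix B]{Bryant} proved that the area $V$ of any M\"obius image of $\psi$ satisfies
\[
V\le\frac{4\pi^2}Y\quad\text{if }r\le2,\qquad V\le\frac{8\pi^2b\sqrt{r+1}}{3\sqrt3\,r}\quad\text{if }r>2 .
\]
As $b^2\le r+\frac14$, the second bound is at most $2\pi^2$. So either $V\le2\pi^2$, or $Y<2$ and $V\le4\pi^2/Y$.

Choose a M\"obius image $\Psi$ with mean zero for the given metric \cite{LY}, and let $\Psi_k=\int\Psi f_k\in\R^6$. Then $\sum_{k\ge1}|\Psi_k|^2=4\pi\Theta$ and $\sum_k\lambda_k|\Psi_k|^2=2V$. Let $E$ be the maximum, over unit vectors $\mathbf e$, of the Dirichlet integral $E_{\mathbf e}$ of $\Psi_{\mathbf e}=\langle\Psi,\mathbf e\rangle$. Since $\lambda_k|\Psi_k|^2\le E$,
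\begin{equation}\label{eq:Hersch}
4\pi\Theta-V\le\sum_{k=1}^2\Big(\frac1{\lambda_k}-\frac12\Big)\lambda_k|\Psi_k|^2\le\delta E .
\end{equation}
Clearly $E\le V$. So if $V\le2\pi^2$, then $\delta\ge2\Theta/\pi-1>0.26$.

In the other case we work in the metric induced by $\Psi$. We have $\Delta\Psi=-2\Psi+2\vec h$ and $\Psi_{\mathbf e}^2+|\nabla\Psi_{\mathbf e}|^2+|\mathbf e^\perp|^2=1$. Integrating by parts, and using the M\"obius invariance of $\mathcal E$,
\[
3E_{\mathbf e}=2V-2\int\big(|\mathbf e^\perp|^2+\Psi_{\mathbf e}\langle\vec h,\mathbf e^\perp\rangle\big)\le2V+\frac12\int|\vec h|^2=\frac{3V+\mathcal E}2 .
\]
For $\sqrt3\le Y<2$ this gives $E\le\frac{\pi^2}6(Y+13/Y)\le8\pi^2/(3\sqrt3)$. Also $V\le4\pi^2/\sqrt3$. By \eqref{eq:Hersch}, $\delta\ge\frac32(\sqrt3\,\Theta/\pi-1)>0.137$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:cones}}
Let $C$ have density $\Theta\le2$. A tangent cone at a point other than $0$ is the product of a line and a two-dimensional area-minimising cone, and so is a sum of planes. If some such point has density $2$, then by monotonicity $C$ is invariant under translation in its direction, and $C$ is a sum of two planes.

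Otherwise, by Allard's theorem, the link $\Si$ is smooth and embedded, with multiplicity one. If it is disconnected, then it has two components of area $4\pi$, and $C$ is a pair of planes. If it is connected, then $g\le1$ by Proposition \ref{prop:genus}. Spheres and flat tori give the plane and $C_{HL}$.

It remains to exclude a non-flat torus, for which we use Propositions \ref{prop:count} and \ref{prop:weyl}. If $n_0\ge5$, then
\[
\Theta\ge F(0)+10F(2)+6F(6)>2.2 .
\]
So $n_0=3$, and $\lambda_2<2=\lambda_3$. For $\lambda\le2$ we have $F(\lambda)-F(2)\ge0.0472(2-\lambda)$. Since $F(0)+8F(2)+8F(6)=1.9798$,
\[
\Theta\ge1.9798+0.0472\big((2-\lambda_1)+(2-\lambda_2)\big).
\]
In particular Lemma \ref{lem:Hersch} applies. With $\delta_k=\lambda_k^{-1}-\frac12$ we have $2-\lambda_k=4\delta_k/(1+2\delta_k)\ge4\delta_k/(1+2\delta)$. Hence
\[
\Theta\ge1.9798+\frac{0.1888\,\delta}{1+2\delta}>1.9798+0.0203>2,
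\]
a contradiction. \qed

\section{Applications}\label{sec:appl}

\subsection{Entropy less than two}

\begin{proof}[Proof of Theorem \ref{thm:two}]
Each cone in a blow-down has density at least one, so $N=1$. By \eqref{eq:static} the flow is a static special Lagrangian. By Theorem \ref{thm:cones} its blow-down is a multiplicity one plane or Harvey--Lawson cone. In the first case it is a plane, by monotonicity. In the second case it is smooth, so by Theorem \ref{thm:Imagi} it is one of \eqref{eq:smoothing}. These are not exact.
\end{proof}

\subsection{Entropy less than three}

\begin{proof}[Proof of Theorem \ref{thm:three}]
A blow-down has $N\le2$. If $N=1$, we are in case (a) by \eqref{eq:static}. If $N=2$, then each of $C_1,C_2$ has density less than two. By Theorem \ref{thm:cones}, each is a multiplicity one plane or Harvey--Lawson cone. If both are planes, Theorem \ref{thm:translator} gives (b) or (c).

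Suppose that $C_1$ is a Harvey--Lawson cone. By Lemma \ref{lem:sep} there are smooth exact flows $M^i_1$ in $B_{R_i}\times I$, with $R_i\to\infty$, converging to $C_1$. As $C_1$ is not smoothly immersed at $0$, their curvatures are unbounded near $0$ at interior times of $I$. The usual point selection argument produces rescalings which converge smoothly to a non-flat ancient solution. This limit is exact and has bounded angle. By the localised monotonicity formula for $M^i_1$, its entropy is at most that of $C_1$, which is $\pi/\sqrt3<2$. This contradicts Theorem \ref{thm:two}.
\end{proof}

\subsection{Singularities}
A Lagrangian immersion is \emph{rational} if the symplectic areas of discs bounded by loops in its domain generate a discrete subgroup of $\R$. A zero-Maslov flow is Hamiltonian, so this subgroup does not depend on time. By a Type II blow-up at $(x_0,T)$ we mean a non-flat smooth limit, with bounded curvature, of parabolic rescalings by factors $\sigma_i\to\infty$ about points $(x_i,t_i)\to(x_0,T)$. One exists at each singular point, by point selection.

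\begin{proof}[Proof of Corollary \ref{cor:sing}]
A Type II blow-up has bounded angle, and it is almost calibrated if the flow is. By the monotonicity formula, its entropy is at most the Gaussian density at $(x_0,T)$.

It is also exact. Indeed, a loop in the blow-up bounding a disc of symplectic area $\alpha$ gives loops in the original flow which bound discs of area $\sigma_i^{-2}(\alpha+o(1))$. By rationality these areas vanish for large $i$, so $\alpha=0$.

If the density were less than $2$, Theorem \ref{thm:two} would make the blow-up flat. If it is less than $3$ and the flow is almost calibrated, then Theorem \ref{thm:three} applies, and case (b) is excluded because the blow-up is not flat.
\end{proof}

\end{document}
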